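# Shadowing times and the square-root law for randomly forced chaotic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how long a computed orbit of $x_n=f(x_{n-1})+\omega_n$ stays close to an exact orbit with the same forcing. Here $f$ is an analytic torus diffeomorphism and $\{\omega_n\}$ is i.i.d., for example Gaussian with arbitrarily small variance. Hammel, Yorke, Grebogi and Sauer conjectured that, for typical chaotic planar maps, one-step errors of size $\delta$ allow shadowing within $\sqrt\delta$ for about $1/\sqrt\delta$ steps. We settle the randomly forced form of this conjecture. For symplectic maps it holds in every dimension, and the rescaled shadowing time converges to an exponential law, whose rate we identify. For dissipative surface maps the answer depends on a Cramér exponent $\alpha$. The same limit law holds if $\alpha>1$, while the shadowing time is $\delta^{-\alpha/2+o(1)}$ if $\alpha\le1$. Both $\alpha>1$ and $\alpha<1$ occur on open sets of maps.

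## 1 Introduction

This paper studies how faithfully a computer can follow the sequence
$$x_n=f(x_{n-1})+\omega_n,\qquad n=1,2,\dots,\tag{1.1}$$
where $f$ is a diffeomorphism of a torus and $\{\omega_n\}$ is an i.i.d. forcing sequence. An error of size $\delta$ is made at each step, so the output satisfies $y_n=f(y_{n-1})+\omega_n+\delta\xi_n$ with $\xi_n$ bounded. In a chaotic system, $\{y_n\}$ separates from the exact orbit with the same initial point after about $\log(1/\delta)$ steps. It may stay near an exact orbit with a different initial point for much longer. The *shadowing time* is
$$T(\varepsilon)=\sup\big\{N:\ \text{some solution of (1.1) has } \operatorname{dist}(x_n,y_n)\le\varepsilon \text{ for } 0\le n\le N\big\}.\tag{1.2}$$
The solution in (1.2) must use the same forcing as the computed orbit.

Uniformly hyperbolic systems can be shadowed forever (Anosov 1967, Bowen 1975). On the basis of computer-assisted studies of non-hyperbolic examples, Hammel, Yorke and Grebogi (1987, 1988) conjectured that
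$$T(\sqrt\delta)\approx 1/\sqrt\delta\tag{1.3}$$
for typical chaotic dissipative maps of the plane. Grebogi, Hammel, Yorke and Sauer (1990) proposed the same law for Hamiltonian maps such as the standard map. The heuristic explanation in these works is that shadowing ends at a near-tangency of the stable and unstable directions. Sauer, Grebogi and Yorke (1997) later predicted other power laws when a finite-time Lyapunov exponent fluctuates about zero.

The rigorous literature has taken three directions. Sauer and Yorke (1991) and Chow and Palmer (1992) gave criteria that can be checked along a particular computed orbit, but these do not say how long the check will succeed. Tikhomirov (2015) showed that if all pseudo-orbits can be shadowed with both exponents in (1.3) improved, then $f$ is structurally stable. Finally, polynomial shadowing of random pseudo-orbits was proved for linear skew products by Tikhomirov (2014) and by Monakov and Tikhomirov (2020). The latter authors note that no general statement of the form (1.3) was known.

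We prove (1.3) for the forced system (1.1) and find the limits of its validity. For symplectic $f$ satisfying an explicit irreducibility condition, we show that
$$\mathbb P\big(T(\sqrt\delta)<N\big)\le CN\sqrt\delta\tag{1.4}$$
for every numerical scheme that does not look at the future forcing. For round-off errors, and for independent errors, we obtain
$$\lim_{\delta\to0}\mathbb P\big(\sqrt\delta\,T(b\sqrt\delta)\ge t\big)=e^{-\kappa_bt}.\tag{1.5}$$
The time scale remains $1/\sqrt\delta$ even if the tolerance is relaxed to any positive power of $\delta$. These results apply to the standard map at every nonzero parameter. For a general chaotic surface map, let $\alpha$ be the positive zero of the exponential growth rate of $\mathbb E\|Df(x_{n-1})\cdots Df(x_0)\|^{-s}$. We show that (1.4) and (1.5) persist if $\alpha>1$, and that (1.3) is false if $\alpha<1$.

The main estimate bounds the linear response to the errors by $(D^-+D^+)/|\sin\theta|$. Here $\theta$ is the angle between the stable and unstable spaces, and $D^\pm$ are perpetuities of the type studied by Kesten (1973). The reciprocal angle has tail index one, and the law (1.3) holds when the perpetuities have lighter tails. In that case each near-tangency reduces the shadowing problem to one quadratic equation, and shadowing ends at the first such equation that has no admissible root.

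The forcing is essential to our proofs. Its law is fixed as $\delta\to0$, and we make no claim about unforced maps. The same kind of randomization was used by Blumenthal, Xue and Young (2017) to estimate the Lyapunov exponent of the standard map.

## 2 Statement of results

### 2.1 Preliminaries: the model and the hypotheses

Let $\mathbb T=\mathbb R^{2d}/\mathbb Z^{2d}$. Identify $\mathbb R^{2d}$ with $\mathbb C^d$, let $J$ be multiplication by $i$, and put $[u,v]=\langle Ju,v\rangle$. Throughout, $f$ is a real-analytic diffeomorphism of $\mathbb T$ of one of two kinds:

- the *Hamiltonian case*: $d\ge1$ and $Df$ preserves $[\cdot,\cdot]$;
- the *surface case*: $d=1$ and $f$ preserves orientation.

In both cases $[Df(x)u,Df(x)v]=\chi(x)[u,v]$, with $\chi\equiv1$ and $\chi=\det Df$ respectively. Set $\hat A(x)=Df(x)/\sqrt{\chi(x)}\in Sp(2d,\mathbb R)$.

The $\omega_n$ have a strictly positive Lipschitz density $p$ on $\mathbb T$. Then (1.1) has a unique stationary density $\pi$, which is Lipschitz and lies between $\inf p$ and $\sup p$. Let $\{X_n\}_{n\in\mathbb Z}$ be the stationary chain, and put $A_n=Df(X_n)$. Write $\Phi(n,k)=A_{n-1}\cdots A_k$ for $n\ge k$, and $\Phi(k,n)=\Phi(n,k)^{-1}$. The Lyapunov exponents of $\Phi$ are $\lambda_1\ge\dots\ge\lambda_{2d}$.

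**Hypothesis $(H_1)$.** The matrices $\hat A(x)$, $x\in\mathbb T$, generate a Zariski dense subgroup of $Sp(2d,\mathbb R)$.

**Hypothesis $(H_2)$.** Some product $\hat A(x_1)\cdots\hat A(x_k)$ has $2d$ distinct eigenvalues of modulus one.

The second hypothesis excludes uniform hyperbolicity. It is used only to show that the rate in (1.5) is positive.

***Examples.*** Let $f(x,y)=(x+y+\nabla V(x),\,y+\nabla V(x))$, with $V$ analytic on $\mathbb R^d/\mathbb Z^d$. Then $(H_1)$ holds if the nonzero frequencies $k$ of $V$ span $\mathbb R^d$ and cannot be split into two mutually orthogonal classes. Indeed, the Zariski closure then contains all symplectic transvections along the vectors $(0,k)$ and $(k,k)$. A subspace whose transvections all lie in the closure can be enlarged by any of these vectors that is not $[\cdot,\cdot]$-orthogonal to it, and transvections generate $Sp(2d,\mathbb R)$. Also, $(H_2)$ holds if some $D^2V(x)$ has $d$ distinct eigenvalues in $(-4,0)$. In particular, the standard map satisfies both hypotheses at every nonzero parameter.

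***The exponent $\alpha$.*** Under $(H_1)$, we have $\lambda_d>0$ in the Hamiltonian case (Section 3.1), and there we set $\alpha=\infty$. In the surface case, when $\lambda_1>0$, we set
$$\Lambda(s)=\lim_{n\to\infty}\frac1n\log\mathbb E\|\Phi(n,0)\|^{-s},\qquad \alpha=\sup\{s>0:\Lambda(s)<0\}.$$
We shall see that the limit exists and that $\alpha\in(0,\infty]$. By convexity, $\Lambda<0$ on $(0,\alpha)$ and $\Lambda>0$ on $(\alpha,\infty)$. The two definitions agree for area-preserving maps, since then $\|\Phi\|\ge1$.

***Numerical schemes.*** Let $z_0\sim\pi$, and set
$$y_n=z_n+\delta\xi_n,\qquad z_{n+1}=f(y_n)+\omega_{n+1},\qquad \xi_n\in[-1,1]^{2d}.$$
The scheme is *causal* if, for each $n$, $\omega_{n+1}$ is independent of $(z_0,\xi_0,\dots,\xi_n,\omega_1,\dots,\omega_n)$. This allows systematic errors and errors chosen by an adversary who knows the past. Two causal schemes are of special interest.

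- **(R)** *Round-off.* Here $1/\delta$ is an integer and $y_n$ is the point of $\delta\mathbb Z^{2d}/\mathbb Z^{2d}$ nearest to $z_n$.
- **(N)** *Independent errors.* The $\xi_n$ are i.i.d. with a fixed symmetric density, and are independent of $z_0$ and $\{\omega_n\}$.

The *error law* is the uniform law on $[-\frac12,\frac12]^{2d}$ for (R), and the law of $\xi_0$ for (N).

### 2.2 The square-root law

**Theorem 2.1.** *Assume $(H_1)$ and $\lambda_1>0$. Let $s=1$ if $\alpha>1$, and let $s\in(0,\alpha)$ otherwise. For each $b<\infty$ there is a constant $C$ such that every causal scheme satisfies*
$$\mathbb P\big(T(\varepsilon)<N\big)\le CN(\delta/\varepsilon)^s,\qquad N\ge1,\quad 0<\delta\le\varepsilon\le\min\{1,b\sqrt\delta\}.$$

**Theorem 2.2.** *Assume $(H_1)$, $\lambda_1>0$ and $\alpha>1$, and consider scheme* (R) *or* (N). *Let $\varepsilon/\sqrt\delta\to b\in(0,\infty]$, with $\varepsilon=O(\delta^\gamma)$ for some $\gamma>0$. Then*
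$$\lim_{\delta\to0}\mathbb P\big(\sqrt\delta\,T(\varepsilon)\ge t\big)=e^{-\kappa_bt},\qquad t\ge0,$$
*where $\kappa_b<\infty$ is given by (4.3). If $(H_2)$ holds, then $\kappa_b\ge\kappa_\infty>0$.*

**Remark 2.3.** The rate is an integral over orbits along which the stable and unstable spaces are exactly tangent. In the notation of Section 4,
$$\kappa_\infty=4\int_{\{M<1\}}\sqrt{(-qm)_+}\;d\nu .$$
Here $q$ measures the relative curvature at the tangency, and $m$ is a Melnikov sum of the errors. The condition $M<1$ ensures that each tangency is counted once.

### 2.3 Failure of the law for dissipative maps

**Theorem 2.4.** *In the surface case, assume $(H_1)$, $\lambda_1>0$ and $\alpha\le1$, and consider scheme* (R) *or* (N). *If $\delta^{1-\gamma}\le\varepsilon\le b\sqrt\delta$ for some $\gamma>0$ and $b<\infty$, then*
$$\frac{\log T(\varepsilon)}{\log(\varepsilon/\delta)}\to\alpha\quad\text{in probability as }\delta\to0.$$
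*In particular, $T(\sqrt\delta)=\delta^{-\alpha/2+o(1)}$ in probability.*

Neither regime is exceptional. In the next result, analytic maps carry the $C^1$ topology.

**Theorem 2.5.** *Let $d=1$ and fix the density $p$.*

(i) *Every area-preserving map satisfying $(H_1)$ has a neighborhood in which $(H_1)$ holds, $\lambda_1>0$ and $\alpha>2$.*

(ii) *For each $\alpha_0>0$ there is a nonempty open set of maps for which $(H_1)$ holds, $\lambda_1>0>\lambda_1+\lambda_2$ and $\alpha<\alpha_0$.*

### 2.4 Structure of the paper

Section 3 develops the linear theory and proves Theorem 2.1. Section 4 describes the near-tangencies and their occurrence times. Theorem 2.2 is proved in Section 5, and Theorems 2.4 and 2.5 in Section 6. The letters $c,C$ denote positive constants that do not depend on $\delta$.

## 3 Background: the derivative cocycle and its Green operator

### 3.1 The stable and unstable spaces

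We assume $(H_1)$ from now on. Call $(X_j)_{j<0}$ the *past* and $(X_j)_{j\ge0}$ the *future*. Relative to the product of their laws, their joint law has the continuous density
$$\psi=\frac{p(X_0-f(X_{-1}))}{\pi(X_0)}\in[C_p^{-1},C_p],\qquad C_p=\frac{\sup p}{\inf p}.\tag{3.1}$$
Hence $C_p^{-1}\mathbb E\|\Phi(n,0)\|^{-s}$ is supermultiplicative, and
$$\Lambda(s)=\sup_n\frac1n\log\big(C_p^{-1}\,\mathbb E\|\Phi(n,0)\|^{-s}\big).\tag{3.2}$$

The chain can be constructed so that, independently at each step and with probability $\frac12\inf p$, the new state is drawn uniformly. Consequently, events separated by $n$ steps have covariance at most $Ce^{-cn}$. The products of the $\hat A(X_n)$ over the cycles between these regenerations are i.i.d., and the support of their law contains every $\hat A(x)$.

An i.i.d. product in $Sp(2d,\mathbb R)$ with finite logarithmic moment, whose support generates a Zariski dense group, has $2d$ distinct Lyapunov exponents (Guivarc'h and Raugi 1985; Goldsheid and Margulis 1989; see Benoist and Quint 2016, Chapter 10). Therefore $\lambda_d>\lambda_{d+1}$. In the Hamiltonian case this gives $\lambda_d>0>\lambda_{d+1}$.

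In the surface case, stationarity gives the relative entropy formula (cf. Baxendale 1989)
$$\lambda_1+\lambda_2=\int\log\chi\,d\pi=-\mathbb E\,\mathrm{Ent}\big((f+\omega_1)_*\pi\,\big|\,\pi\big)\le0.\tag{3.3}$$
Thus $\lambda_2<0$. Equality in (3.3) forces $\pi$ to be uniform and $f$ to preserve area.

Let $\mathcal L$ be the space of Lagrangian subspaces, with its $U(d)$-invariant probability $dW$. By Oseledets' theorem, the top $d$ and bottom $d$ exponents define transversal, equivariant spaces $U_n,S_n\in\mathcal L$. The space $U_0$ is a function of the past, and $S_0$ is a function of the future. Let $\zeta_n$ be the law of $\hat A(x_1)\cdots\hat A(x_n)$ when the $x_i$ are independent and uniform.

**Lemma 3.1.** (i) *Some $\zeta_{n_0}$ is absolutely continuous on $Sp(2d,\mathbb R)$.*

(ii) *The laws of $U_0$ and $S_0$ have bounded densities $\rho^-$ and $\rho^+$.*

(iii) *Under $(H_2)$, these densities are positive almost everywhere.*

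**Proof.** (i) Let $\mathfrak a(x)$ be the span of the matrices $(\partial_i\hat A(x))\hat A(x)^{-1}$. By $(H_1)$, $\hat A$ is not constant, so some $\mathfrak a(x_*)$ is nonzero. After right translation, the differential of the product map has image
$$\sum_i\mathrm{Ad}\big(\hat A(x_1)\cdots\hat A(x_{i-1})\big)\,\mathfrak a(x_i).$$
The adjoint representation is irreducible, so by $(H_1)$ the conjugates of $\mathfrak a(x_*)$ by such products span the Lie algebra. If the image is a proper subspace, it can therefore be enlarged by appending a suitable word followed by $x_*$. Hence some product map is a submersion at one point. By analyticity it is a submersion almost everywhere.

(ii) The law $\mu$ of $U_0$ satisfies
$$(\inf p)^n\,\zeta_n*\mu\le\mu\le(\sup p)^n\,\zeta_n*\mu.$$
Write $\zeta_{n_0}=\zeta'+\zeta''$, where $\zeta'$ has bounded density and $\zeta''$ has mass at most $\eta$. Both are supported in a fixed compact set. Then $\zeta'*\mu'\le C_\eta\,dW$ for every probability $\mu'$, and $\zeta''*dW\le C\eta\,dW$. For small $\eta$, iteration of $\mu\le CC_\eta\,dW+C\zeta''*\mu$ shows that $\mu$ has bounded density. For $S_0$, use the inverse matrices.

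(iii) All words close to the one in $(H_2)$ are conjugate to unitary matrices, so their inverses are limits of their positive powers. By (i), the closed semigroup generated by the $\hat A(x)$ then contains a group of positive Haar measure. It is therefore all of $Sp(2d,\mathbb R)$. If $\mu(E)=0$, the continuous function $A\mapsto\mu(A^{-1}E)$ vanishes on the support of every $\zeta_n$, and hence everywhere. Averaging over $U(d)$ shows that $E$ is null. The proof for $S_0$ is the same. ∎

***Angles.*** For $U,S\in\mathcal L$ there are an orthonormal basis $u_1,\dots,u_d$ of $U$ and angles $\vartheta_i\in(-\pi/2,\pi/2]$ such that the vectors $\bar u_i=e^{\vartheta_iJ}u_i$ form an orthonormal basis of $S$. We have $[u_i,\bar u_j]=\mathbf 1_{\{i=j\}}\sin\vartheta_i$. Order the angles by increasing modulus, and put $\theta(U,S)=\vartheta_1$ and $\theta'(U,S)=\vartheta_2$, with $\theta'=\pi/2$ if $d=1$. If $\theta\ne0$, the projection onto $S$ along $U$ has norm $1/|\sin\theta|$, and
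$$|w|\,|\sin\theta|\le\max_{g\in U,\,|g|=1}[g,w]+\max_{h\in S,\,|h|=1}[h,w].\tag{3.4}$$

Replacing $U$ by $e^{tJ}U$ subtracts $t$ from every angle, modulo $\pi$. Hence $\{U:|\theta(U,S)|\le\eta\}$ has measure at most $2d\eta/\pi$. This averaging is an analogue of the estimate of Wegner (1981). Put $\theta_n=\theta(U_n,S_n)$. By (3.1) and Lemma 3.1,
$$\mathbb P(|\theta_0|\le\eta\mid\text{past})\le C\eta,\qquad \mathbb P(|\theta_0|\le\eta\mid\text{future})\le C\eta.\tag{3.5}$$
For the distribution of Oseledets angles in other settings, see Bochi and Lessa (2025).

### 3.2 Moment estimates

Let $\Psi(n,k)$ be the cocycle generated by $A_n/\chi(X_n)$, so that $[\Psi(n,k)g,\Phi(n,k)w]=[g,w]$. For $\Theta\in\{\Phi,\Psi\}$, $W\in\mathcal L$ and $n\in\mathbb Z$, set
$$I^\Theta_n(W)=\big\|(\Theta(n,0)|_W)^{-1}\big\|.$$

**Lemma 3.2.** (i) *As $n\to\infty$, $n^{-1}\log I_n^\Phi(W)\to-\lambda_d$ in probability, uniformly in $W$.*

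(ii) *If $\lambda_1>0$, there is $s_0\in(0,1)$ such that $\sup_W\mathbb E\,I_n^\Theta(W)^{s_0}\le Ce^{-c|n|}$ for $n\in\mathbb Z$ and both $\Theta$.*

**Proof.** By Oseledets' theorem, the limit in (i) holds almost surely when $W$ is uniform and independent of the chain. For fixed $W$, the joint law of $\Phi(n_0,0)W$ and $(X_j)_{j\ge n_0}$ is at most a constant times the product of $\zeta_{n_0}*\delta_W$ and the law of the future. The decomposition $\zeta_{n_0}=\zeta'+\zeta''$ now gives the uniformity.

Let $g(n)=\sup_W\mathbb E\,I_n^\Phi(W)^{s_0}$. By (3.1), $g(n+k)\le C_p\,g(n)g(k)$. Take $s_0=t/n$. Since $I_n^\Phi\le C^n$, part (i) gives $g(n)\le e^{-t\lambda_d/2}+C^t\,o(1)$. Choosing $t$ and then $n$ large makes $g(n)<1/(2C_p)$, and exponential decay follows. The argument also applies to $\Psi$ and to negative times, because each of these cocycles has $d$ positive exponents. ∎

Assume $\lambda_1>0$ until Section 6.2. By (3.1), the space $W$ in (ii) may depend on the past if $n>0$, and on the future if $n<0$. Note that $\|\Theta(-n,0)|_{U_0}\|$ has the law of $I_n^\Theta(U_0)$, and $\|\Theta(n,0)|_{S_0}\|$ has the law of $I_{-n}^\Theta(S_0)$. Define
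$$D_n^-=\sum_{j\le n}\|\Psi(j,n)|_{U_n}\|,\qquad D_n^+=\sum_{j\ge n}\|\Psi(j,n)|_{S_n}\|,\qquad K_n=\frac{D_n^-+D_n^+}{|\sin\theta_n|}.$$

**Proposition 3.3.** *With $s$ as in Theorem 2.1, $\mathbb E(D_0^\pm)^s<\infty$ and $\mathbb P(K_0>t)\le Ct^{-s}$.*

**Proof.** *Step 1.* We first show that every $A\in Sp(2d,\mathbb R)$ satisfies
$$\int\big\|(A|_W)^{-1}\big\|_{HS}^2\,dW=d.\tag{3.6}$$
This is a computation of the Maslov index (Arnold 1967). Let $e_i(t)$ be a smooth orthonormal basis of $Ae^{tJ}W$, regarded as the columns of a unitary matrix. The argument of its determinant has derivative $\sum_i[e_i,\dot e_i]$. The vector $\dot e_i-AJA^{-1}e_i$ lies in the Lagrangian $Ae^{tJ}W$, so this derivative equals $\sum_i|A^{-1}e_i|^2$. Its integral over $[0,\pi]$ is a multiple of $\pi$, depends continuously on $A$, and equals $\pi d$ at the identity. Averaging over $W$ gives (3.6).

*Step 2.* Put $\chi_n=\chi(X_0)\cdots\chi(X_{n-1})$. This is the Jacobian at $X_0$ of a diffeomorphism determined by $\omega_1,\dots,\omega_n$, so $\mathbb E\chi_n\le\sup\pi$. By (3.1), Lemma 3.1 and (3.6),
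$$\mathbb E\,I_n^\Psi(U_0)^2\le C\,\mathbb E\chi_n\le C.$$
Interpolation with Lemma 3.2 gives $\mathbb E\,I_n^\Psi(U_0)\le Ce^{-cn}$. Hence $\mathbb ED_0^-<\infty$. In the Hamiltonian case, the same argument in reversed time gives $\mathbb ED_0^+<\infty$.

In the surface case, $\|\Psi(-n,0)\|=\|\Phi(0,-n)\|$. For an invertible $2\times2$ matrix $A$ and $s\le1$, the average of $|Ae|^{-s}$ over unit vectors $e$ is at most $C\|A\|^{-s}(1+\log(\|A\|\|A^{-1}\|))$. Therefore
$$\mathbb E\,I_{-n}^\Psi(S_0)^s\le Cn\,\mathbb E\|\Phi(n,0)\|^{-s}.$$
This is summable because $\Lambda(s)<0$.

*Step 3.* By (3.5),
$$\mathbb P(K_0>t)\le\sum_\pm\mathbb P\big(|\sin\theta_0|<2D_0^\pm/t\big)\le\sum_\pm\mathbb E\min\{1,CD_0^\pm/t\}\le Ct^{-s}.\qquad∎$$

### 3.3 The Green operator and the proof of Theorem 2.1

The *defect* of a sequence $w$ is $r_n=w_n-A_{n-1}w_{n-1}$. If $g_j=\Psi(j,n)g_n$, then
$$[g_n,w_n]-[g_k,w_k]=\sum_{k<j\le n}[g_j,r_j].\tag{3.7}$$
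For finitely supported $r$, define $(Gr)_n$ by the conditions
$$[g,(Gr)_n]=\sum_{j\le n}[\Psi(j,n)g,r_j]\quad(g\in U_n),\qquad [h,(Gr)_n]=-\sum_{j>n}[\Psi(j,n)h,r_j]\quad(h\in S_n).\tag{3.8}$$
By (3.7), $Gr$ has defect $r$, and every finitely supported sequence with defect $r$ equals $Gr$. By (3.4),
$$|(Gr)_n|\le K_n\|r\|_\infty.\tag{3.9}$$

**Lemma 3.4.** *Every causal scheme can be coupled with $\{X_n\}$ so that, with probability at least $1-CN\delta$, we have $\operatorname{dist}(y_n,X_n)\le C\delta$ for $0\le n\le N$. For* (R) *and* (N), *we may also arrange that on this event $\xi_0,\dots,\xi_N$ agree with an i.i.d. sequence that has the error law and is independent of $\{X_n\}$.*

**Proof.** Given the history, $z_n$ has density $p(\cdot-f(y_{n-1}))=p(\cdot-f(z_{n-1}))+O(\delta)$. Couple $z_n$ with $X_n$ maximally at each step. For (N), apply this to the pairs $(z_n,\xi_n)$.

For (R), choose $z_n'$ uniformly in the lattice cell centered at $y_n$. Given the history, $(z_n',\xi_n)$ has density
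$$p\big(y_n-\delta\xi_n-f(y_{n-1})\big)=p\big(z_n'-f(z_{n-1}')\big)+O(\delta)$$
on $\mathbb T\times[-\frac12,\frac12]^{2d}$. At time zero the density is $\pi(z_0')+O(\delta)$. Now couple $z_n'$ with $X_n$. ∎

We work on this coupling event. For (R) and (N), we let $\{\xi_n\}_{n\in\mathbb Z}$ denote the i.i.d. sequence. For small $w$, the sequence $x_n=y_n+w_n$ solves (1.1) on $[0,N]$ exactly when the defect of $w$ satisfies $r_n=F_n(w_{n-1})$ for $1\le n\le N$, where
$$\begin{aligned}F_n(w)&=f(y_{n-1}+w)-f(y_{n-1})-A_{n-1}w-\delta\xi_n\\&=-\delta\xi_n+\tfrac12D^2f(X_{n-1})(w,w)+O(\delta|w|+|w|^3).\end{aligned}\tag{3.10}$$
Write $F(w)$ for the sequence equal to $F_n(w_{n-1})$ on $[1,N]$ and to zero elsewhere.

**Proof of Theorem 2.1.** If $\|w\|_\infty\le\varepsilon$, then $\|F(w)\|_\infty\le C_b\delta$. Suppose that $K_n\le\varepsilon/(C_b\delta)$ for $0\le n\le N$. By (3.9), the map $w\mapsto GF(w)$, restricted to $[0,N]$, preserves the ball of radius $\varepsilon$. Brouwer's theorem gives a fixed point, and hence $T(\varepsilon)\ge N$. By Proposition 3.3 and Lemma 3.4, the exceptional probability is at most $CN(\delta/\varepsilon)^s+CN\delta$. ∎

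### 3.4 Two auxiliary estimates

Set $\ell=\lceil\log^2\delta\rceil$ and $L=\ell^2$. Let $\mathcal G$ be the event that, for all $|n|\le1/\delta$, all $i\ge\ell$ and both $\Theta$,
$$|\sin\theta_n|\ge\delta^4,\qquad\|\Theta(n-i,n)|_{U_n}\|+\|\Theta(n+i,n)|_{S_n}\|\le e^{-ci}.$$
For small $c$, (3.5) and Lemma 3.2 give $\mathbb P(\mathcal G^c)\le C\delta^3$.

Next, fix $W_0\in\mathcal L$ and put $W_n=\Phi(n,0)W_0$. For $n>0$, define the function of the future
$$H_n=\frac{D_n^++\sum_{j=0}^n\|\Psi(j,n)|_{W_n}\|}{|\sin\theta(W_n,S_n)|}.$$
Apply (3.4) to the pair $(W_n,S_n)$ and use (3.7). For any sequence $w$ with defect $r$, and any $n'\ge n$, this gives
$$|w_n|\le H_n\Big(|w_0|+\max_{0<j\le n'}|r_j|+\|\Psi(n',n)|_{S_n}\|\,|w_{n'}|\Big).\tag{3.11}$$
For $n<0$, define $H_n$ in the same way from $D_n^-$ and $U_n$. It is a function of the past, and the time-reversed form of (3.11) holds. The numerator of $H_n$ has a bounded moment of order $s_0$, and its angle obeys the bound in (3.5). Therefore
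$$\sup_{n\ne0}\mathbb P(H_n>t)\le Ct^{-s_0/2}.\tag{3.12}$$

## 4 Characterizing the near-tangencies

### 4.1 A local limit theorem

Let $u=u_1$ and $\bar u=\bar u_1$ be the first principal vectors of $(U_0,S_0)$. Put
$$v_n=\Phi(n,0)u,\quad\varphi_n=\Psi(n,0)u\quad(n\le0);\qquad v_n=\Phi(n,0)\bar u,\quad\varphi_n=\Psi(n,0)\bar u\quad(n>0).$$
Both sequences are summable. Define $\sigma=\theta_0/\sqrt\delta$ and
$$m=\sum_j[\varphi_j,\xi_j],\qquad q=\frac12\sum_j\big[\varphi_j,D^2f(X_{j-1})(v_{j-1},v_{j-1})\big],\qquad M=\max_{n\ne0}|v_n||\varphi_n|.$$
For $b\in(0,\infty]$, set
$$\Gamma_b=\inf\big\{|q\tau-m/\tau|:\ 0<\tau\|v\|_\infty<b\big\}.\tag{4.1}$$
Then $\Gamma_b\downarrow\Gamma_\infty=2\sqrt{(-qm)_+}$ as $b\to\infty$. Neither $M$ nor $\Gamma_b$ depends on the sign of $u$. The corresponding quantities at a time $k$ are defined by shifting.

Let $Z^-$ consist of the past, the space $U_0$, and the two sequences $(\Theta(j,0)\Pi_{U_0})_{j\le0}$, where $\Pi$ denotes orthogonal projection. Define $Z^+$ likewise from the future and $S_0$, and put $Z=(Z^-,Z^+,\xi)$. We give the matrix sequences the summable norm and the other sequences the product topology. Then $Z$ takes values in a Polish space. Up to sign, $v,\varphi,m,q$ and $M$ are continuous functions of $Z$ wherever $|\theta|<|\theta'|$. So is $\Gamma_b$, if also $m\ne0$.

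Define a $U(d)$-invariant measure on tangent pairs of Lagrangians by
$$\int g\,d\mathfrak m=\frac1\pi\iint\sum_i g(e^{\vartheta_iJ}U,S)\,dU\,dS .$$
The angles of almost every pair are distinct, so $\theta=0\ne\theta'$ holds $\mathfrak m$-a.e. Let $P_U^-$ be the conditional law of $Z^-$ given $U_0=U$, and define $P_S^+$ similarly. With $\psi$ from (3.1), set
$$\nu(dZ)=\psi\,\rho^-(U)\rho^+(S)\,P_U^-(dZ^-)\,P_S^+(dZ^+)\,\mathfrak m(dU,dS)\,\mathbb P(d\xi).\tag{4.2}$$
This finite measure is well defined, because both marginals of $\mathfrak m$ are multiples of $dW$. The rate in Theorem 2.2 is
$$\kappa_b=2\int_{\{M<1\}}\Gamma_b\,d\nu.\tag{4.3}$$

**Lemma 4.1.** *For each $B<\infty$, we have the weak convergence*
$$\delta^{-1/2}\,\mathbb P\big((Z,\sigma)\in\cdot\,,\ |\sigma|\le B\big)\Rightarrow\nu\otimes\mathrm{Leb}|_{[-B,B]}.$$
*Moreover, $\nu(m=0)=\nu(M=1)=0$.*

**Proof.** Invariance under $U\mapsto e^{tJ}U$ gives
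$$\iint\sum_i g(U,S,\vartheta_i)\,dU\,dS=\int_{-\pi/2}^{\pi/2}\int g(e^{-tJ}U,S,t)\,d\mathfrak m\,dt .$$
In particular, the pairs with two angles in $[-B\sqrt\delta,B\sqrt\delta]$ have measure at most $2B\sqrt\delta\,\mathfrak m(|\theta'|\le2B\sqrt\delta)=o(\sqrt\delta)$.

Since $\psi$ is bounded and continuous, it suffices to treat independent $Z^-$ and $Z^+$, and test functions of the product form $g^-(Z^-)g^+(Z^+)g^0(\sigma)$. Their rescaled expectation is
$$\int_{-B}^Bg^0(\sigma)\int\bar g^-(e^{-\sigma\sqrt\delta J}U)\,\bar g^+(S)\,d\mathfrak m\,d\sigma+o(1),$$
where $\bar g^\pm(W)=\rho^\pm(W)\int g^\pm\,dP_W^\pm$ is bounded. Rotations act continuously on $L^1(\mathcal L)$, so the convergence follows.

Since $\varphi_0\ne0$ and $\xi_0$ has a density, $\nu(m=0)=0$. At a tangency, $|v_n||\varphi_n|=|\hat A_nu|^2$ for $n>0$, where $\hat A_n=\hat A(X_{n-1})\cdots\hat A(X_0)$. By the invariance of $\mathfrak m$, the $\nu$-law of $(Z^+,\pm u)$ is absolutely continuous with respect to the law obtained by sampling $Z^+$ and then choosing $u$ uniformly on the unit sphere of $S_0$. Under the latter law, given $X_0,\dots,X_{n-1}$, the space $S_n$ has a density. Hence $u$ has a density on the unit sphere of $\mathbb R^{2d}$.

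It follows that $|\hat A_nu|\ne1$ almost surely, unless $\hat A_n$ is orthogonal. This exception is null by analyticity, since otherwise all words of length $n$ would be orthogonal, contrary to $(H_1)$. The case $n<0$ is symmetric. ∎

### 4.2 The singular part of the Green operator

Fix $\eta\in(0,1/12]$. Call the time $0$ *regular* if
$$\max\Big\{D_0^-+D_0^+,\ \ |\sin\theta'(U_0,S_0)|^{-1},\ \max_{0<|n|\le4L}H_n\Big\}\le\delta^{-\eta/4}.$$
Each of $D_0^\pm$ and $H_n$ depends only on the past or only on the future. Thus (3.5), (3.12) and Lemma 4.1 give
$$\mathbb P\big(|\sigma|\le B,\ 0\text{ is not regular}\big)=o(\sqrt\delta).\tag{4.4}$$

**Lemma 4.2.** *Put $a(r)=\sum_j[\varphi_j,r_j]/\sin\theta_0$. If $0$ is regular and $\delta$ is small, then for $|n|\le4L$,*
$$|(Gr)_n-a(r)v_n|\le\delta^{-\eta}\|r\|_\infty,\tag{4.5}$$
$$\Big|\frac1{|\sin\theta_n|}-\frac{|v_n||\varphi_n|}{|\sin\theta_0|}\Big|\le\delta^{-\eta}.\tag{4.6}$$

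**Proof.** Expand $(Gr)_0$ in the basis $\{u_i,\bar u_i\}$. By (3.8), the coefficients of $u$ and $\bar u$ are, respectively,
$$\frac1{\sin\theta_0}\sum_{j>0}[\varphi_j,r_j]\qquad\text{and}\qquad\frac1{\sin\theta_0}\sum_{j\le0}[\varphi_j,r_j].$$
The other coefficients are at most $\delta^{-\eta/2}\|r\|_\infty$ in modulus. Since $|u-\bar u|\le|\theta_0|$, the vector $(Gr)_0$ lies within $C\delta^{-\eta/2}\|r\|_\infty$ of both $a(r)u$ and $a(r)\bar u$.

For $n>0$, apply (3.11) to the sequence $(Gr)_n-a(r)\Phi(n,0)\bar u$ and let $n'\to\infty$. For $n<0$, argue in reversed time with $u$. This proves (4.5). If $r$ is supported at $n$, then $(Gr)_n$ is the projection of $r_n$ onto $S_n$ along $U_n$. Comparing operator norms in (4.5) gives (4.6). ∎

### 4.3 The occurrence times

Call $k$ a *$B$-tangency* if $|\theta_k|\le B\sqrt\delta$ and $k$ is the first minimizer of $|\theta_n|$ over $|n-k|\le3L$. Distinct $B$-tangencies are more than $3L$ apart.

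Suppose that $\mathcal G$ holds and that $n$ is a regular time with $|\theta_n|\le B\sqrt\delta$. By (4.6), $|\theta_j|\ge\delta^\eta/2$ whenever $\ell\le|j-n|\le4L$. Consequently,
$$n\text{ lies within distance }\ell\text{ of a }B\text{-tangency}.\tag{4.7}$$

Let $E_k$ be the event that $k$ is a $B$-tangency at which $|\sigma|<\Gamma_b$, and put
$$\kappa_{b,B}=2\int_{\{M<1\}}\min\{\Gamma_b,B\}\,d\nu.$$

**Proposition 4.3.** *If $N=\lceil t/\sqrt\delta\rceil$, then $\mathbb P(\text{no }E_k\text{ occurs for }0\le k\le N)\to e^{-t\kappa_{b,B}}$.*

**Proof.** *Step 1.* At a regular time $0$ with $|\sigma|\le B$, (4.6) gives $|\sin\theta_0|/|\sin\theta_n|=|v_n||\varphi_n|+o(1)$, uniformly for $|n|\le3L$. By (4.4) and Lemma 4.1, $E_0$ therefore differs from
$$E_0'=\big\{M<1,\ |\sigma|<\min\{\Gamma_b,B\}\big\}$$
by an event of probability $o(\sqrt\delta)$. The set defining $E_0'$ is a continuity set of $\nu\otimes\mathrm{Leb}$. Hence $\mathbb P(E_0)=\sqrt\delta\,(\kappa_{b,B}+o(1))$.

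*Step 2.* We approximate $E_0$ by a local event. Put $\hat U=\Phi(0,-L)W_0$ and $\hat S=\Phi(0,L)W_0$. By Lemma 3.2, outside an event of probability $O(\delta^3)$, all unit vectors $g\in\hat U$ and $g'\in U_0$ satisfy
$$|[g,g']|=\big|[\Psi(-L,0)g,\Phi(-L,0)g']\big|\le e^{-cL}.$$
Since $JU_0=U_0^\perp$, this says that $\hat U$ is within $Ce^{-cL}$ of $U_0$. The same holds for $\hat S$ and $S_0$.

Form $(\hat Z,\hat\sigma)$ from $\hat U$ and $\hat S$, truncating all sequences at $|j|=\ell$. Outside an event of probability $O(\delta^3)$, its distance from $(Z,\sigma)$ is bounded by a deterministic $o(1)$. Define $\hat E_0$ from $(\hat Z,\hat\sigma)$ as $E_0'$ was defined from $(Z,\sigma)$. This event depends only on the times in $[-L,L]$. By Lemma 4.1, $\mathbb P(E_0\triangle\hat E_0)=o(\sqrt\delta)$.

For $0<k\le3L$, the events $E_0$ and $E_k$ are disjoint. For $k>3L$, (3.1) gives
$$\mathbb P(E_0\cap E_k)\le C\,\mathbb P(|\hat\sigma|\le2B)^2+C\delta^3\le C\delta.$$

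*Step 3.* We finish with the standard block argument for rare excursions; see, for example, Collamore and Mentemeier (2018, Section 6). Divide $[0,N]$ into blocks of length $\lfloor\delta^{-1/4}\rfloor$, separated by gaps of length $3L$. The gaps and the last incomplete block contribute probability $o(1)$. By Bonferroni's inequalities, a given block contains an occurrence with probability $\delta^{1/4}(\kappa_{b,B}+o(1))$.

Replacing $E_k$ by $\hat E_k$ changes each block event by probability $o(\delta^{1/4})$. The new block events are independent up to a total error $CNe^{-cL}$. There are $(t+o(1))\delta^{-1/4}$ blocks, and the result follows. ∎

## 5 Proof of Theorem 2.2

Decreasing $\gamma$ if necessary, assume that $\gamma\le1/3$ and $\varepsilon\le\delta^\gamma$. Take $\eta=\gamma/4$ and $N=\lceil t/\sqrt\delta\rceil$.

For $B,R<\infty$, let $\Omega_{B,R}$ be the event on which the coupling succeeds, $\mathcal G$ holds, and every $k\in[-5L,N+5L]$ with $|\theta_k|\le B\sqrt\delta$ is regular, lies in $[5L,N-5L]$, and satisfies
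$$\sum_n(|v_n|+|\varphi_n|)\le R,\qquad|m|\ge1/R,\qquad\big||\sigma|-\Gamma_b\big|\ge1/R.\tag{5.1}$$
A union bound, using (3.5), (4.4) and Lemma 4.1, gives
$$\lim_{R\to\infty}\limsup_{\delta\to0}\mathbb P(\Omega_{B,R}^c)=0.\tag{5.2}$$
Under (5.1), the parameters $(\sigma,q,m,\|v\|_\infty)$ range over a compact set on which $\Gamma_b$ is continuous. All error terms below are uniform on $\Omega_{B,R}$. When we consider a single $B$-tangency, we shift it to time $0$.

We shall use the following expansion twice. Suppose that $\|r\|_\infty\le1$ and that $r_j=F_j(w_{j-1})$ for $|j|\le\ell$. Suppose also that $\sqrt\delta\,\tau=o(1)$ and
$$w_n=\sqrt\delta\,\big(\tau v_n+o(1+|\tau|)\big),\qquad|n|\le2\ell.$$
On $\mathcal G$ we have $\sum_{|j|>\ell}|\varphi_j|\le\delta^{10}$. Substituting (3.10) into the definition of $a(r)$ therefore gives
$$a(r)\sin\theta_0=\delta\big(q\tau^2-m+o(1+\tau^2)\big).\tag{5.3}$$

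**Lemma 5.1.** *For small $\delta$, if $\Omega_{B,R}$ holds and $E_k$ occurs for some $k\in[0,N]$, then $T(\varepsilon)<N$.*

**Proof.** Suppose that $y+w$ is an exact orbit on $[0,N]$ with $\|w\|_\infty\le\varepsilon$. Extend $w$ by zero and let $r$ be its defect, so that $w=Gr$ and $\|r\|_\infty\le1$. Shift $k$ to $0$ and put $a=a(r)$.

Fix $n_1\le L$, and split $r$ into its parts inside and outside $\{|j|\le n_1+\ell\}$. Estimate the first part by (4.5) and (3.10). Estimate the second by (3.4), (3.8) and the definition of $\mathcal G$. This gives
$$\max_{|n|\le n_1}|w_n-av_n|\le C\delta^{-\eta}\Big(\delta+\max_{|n|\le n_1+2\ell}|w_n|^2\Big).\tag{5.4}$$
Since $|v_0|=1$, it follows that $|a|\le2\varepsilon$.

Put $\mu_i=\max\{|w_n|:|n|\le L-2i\ell\}$. Since $\mu_i\le\delta^\gamma$, (5.4) yields
$$\mu_{i+1}\le R|a|+C\delta^{1-\eta}+\delta^{\gamma/2}\mu_i.$$
After $\lceil2/\gamma\rceil$ iterations, $\mu_i\le2R|a|+C\delta^{1-\eta}$. One more application of (5.4) gives
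$$|w_n-av_n|\le C\delta^{-\eta}(\delta+a^2)=o(\sqrt\delta+|a|),\qquad|n|\le2\ell.$$

Write $a=\sqrt\delta\,\tau$. By (5.3),
$$q\tau^2-\sigma\tau-m=o(1+\tau^2).$$
If $b<\infty$, then $|\tau|\|v\|_\infty\le b+o(1)$. If $b=\infty$, then $\Gamma_\infty\ge1/R$ keeps $q$ away from zero, so $\tau$ is again bounded. Were this possible for arbitrarily small $\delta$, compactness would give limiting parameters with an exact root $\tau$ satisfying $|\tau|\|v\|_\infty\le b$. This root is nonzero because $m\neq0$. Then $|\sigma|=|q\tau-m/\tau|\ge\Gamma_b$, which contradicts $|\sigma|\le\Gamma_b-1/R$. ∎

For the converse, let $b<\infty$. Recall that $\|F(w)\|_\infty\le C_b\delta$ when $\|w\|_\infty\le\varepsilon$, and put $c_b=b/(2C_b)$. Let $\Omega_B'$ be the event that $K_n\le c_b/\sqrt\delta$ for every $n\in[0,N]$ with $|\theta_n|>B\sqrt\delta$. A violation at time $n$ requires, for one choice of sign, both $D_n^\pm>c_bB/4$ and $|\sin\theta_n|<2\sqrt\delta D_n^\pm/c_b$. By (3.5),
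$$\limsup_{\delta\to0}\mathbb P\big((\Omega_B')^c\big)\le Ct\sum_\pm\mathbb E\big[D_0^\pm;\,D_0^\pm>c_bB/4\big].\tag{5.5}$$
Since $\alpha>1$, Proposition 3.3 shows that the right-hand side tends to zero as $B\to\infty$.

**Lemma 5.2.** *Let $b<\infty$. For small $\delta$, if $\Omega_{B,R}\cap\Omega_B'$ holds and no $E_k$ occurs in $[0,N]$, then $T(\varepsilon)\ge N$.*

**Proof.** At every $B$-tangency $k\in[0,N]$ we have $|\sigma|\ge\Gamma_b+1/R$. By (4.1) and compactness, there are $\tau_k>0$ such that
$$\tau_k\|v\|_\infty\le b-c,\qquad|q\tau_k^2-m|\le|\sigma|\tau_k-c,\tag{5.6}$$
with $c=c(b,B,R)>0$. Write $v^k$ and $a^k(\cdot)$ for the sequence $v$ and the functional $a$ centered at $k$. Put $\mathcal I_k=[-\sqrt\delta\,\tau_k,\sqrt\delta\,\tau_k]$. The windows $|n-k|\le2\ell$ are disjoint.

Consider the compact convex set of all $\big((w_n)_{0\le n\le N},(a_k)\big)$ such that

- $a_k\in\mathcal I_k$ for each $k$;
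- $|w_n-a_kv_n^k|\le\delta^{3/4}$ in the window of $k$;
- $|w_n|\le\varepsilon$ outside the windows.

By (5.6), $\|w\|_\infty\le\varepsilon$ on this set. Given one of its points, put $r=F(w)$, and let $a_k'$ be the point of $\mathcal I_k$ nearest to $a^k(r)$. Set
$$w_n'=(Gr)_n+\big(a_k'-a^k(r)\big)v_n^k$$
in the window of $k$, and $w_n'=(Gr)_n$ elsewhere.

In the windows, (4.5) gives $|w_n'-a_k'v_n^k|\le C_b\delta^{1-\eta}\le\delta^{3/4}$. Outside them, (4.7) shows that $|\theta_n|>B\sqrt\delta$, so $|w_n'|\le c_bC_b\sqrt\delta\le\varepsilon$. We have thus defined a continuous self-map, and it has a fixed point by Brouwer's theorem.

Suppose that some $a_k$ at the fixed point is an endpoint of $\mathcal I_k$. Then (5.3) and (5.6) place $a^k(r)$ in the interior of $\mathcal I_k$, contradicting $a_k'=a_k$. Hence every $a_k$ is interior, and so $a_k=a^k(r)$. Therefore $w=GF(w)$ on $[0,N]$, and $y+w$ is an exact orbit. ∎

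**Proof of the limit law.** Combine Lemma 5.1, Proposition 4.3 and (5.2), and let $B\to\infty$. For every $b\in(0,\infty]$ this gives
$$\limsup_{\delta\to0}\mathbb P(T(\varepsilon)\ge N)\le e^{-t\kappa_b}.$$
By Theorem 2.1 the left-hand side is positive for small $t$, so $\kappa_b<\infty$. For $b<\infty$, Lemma 5.2 and (5.5) give the matching lower bound. For $b=\infty$, we have $T(\varepsilon)\ge T(b'\sqrt\delta)$ for each fixed $b'$ and small $\delta$. Since $\kappa_{b'}\downarrow\kappa_\infty$ by dominated convergence, the lower bound follows in this case too. ∎

It remains to prove that the rate is positive.

**Lemma 5.3.** *Under $(H_2)$, $\kappa_\infty>0$.*

**Proof.** *Step 1.* We reduce the claim to $\nu(q\ne0)>0$. Given $Z^\pm$, the variable $m$ is symmetric and has no atom at zero. So it suffices to show that $\nu(q\ne0,\,M<1)>0$.

The time shift by $n$ acts continuously on $Z$, preserves $\mathbb P$, and satisfies $|\theta_n|\le C^{|n|}|\theta_0|$. By Lemma 4.1, it maps $\nu$ to a measure bounded by $C^{|n|}\nu$. At a tangency it multiplies $q$ by a nonzero number. Shifting to a maximizer of $|v_n||\varphi_n|$ gives $M\le1$. Since $\nu(M=1)=0$, the reduction follows.

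*Step 2.* Suppose that $q=0$ holds $\nu$-a.e. The terms of $q$ with $j\le0$ define a cubic form $Q_0(u)$ on $U_0$ that depends on the past. The remaining terms depend only on $u$ and the future.

Under $\nu$, given $(U_0,S_0)$, the law of $(Z^-,Z^+)$ is equivalent to a product measure. Both parts of $q$ are therefore conditionally constant. By Lemma 3.1(iii), the $\nu$-law of $(U_0,\pm u)$ is equivalent to the invariant measure on such pairs. Hence there is a measurable function $Q(W,u)$, odd and homogeneous of degree three in $u$, such that almost surely $Q_0(u)=Q(U_0,u)$ for almost every $u\in U_0$.

Compare times $0$ and $1$. The law of $(X_0,U_0)$ is equivalent to $dx\,dW$. So, with $A=Df(x)$, we have for almost all $(x,W,u)$ that
$$Q(AW,Au)-\chi(x)Q(W,u)=\tfrac12\big[Au,D^2f(x)(u,u)\big].\tag{5.7}$$

Consider the matrices $A=t\hat A$, with $t>0$ and $\hat A$ symplectic, for which $t^{-2}Q(AW,Au)-Q(W,u)$ agrees almost everywhere with a cubic form in $u\in\mathbb R^{2d}$. They form a group. By (5.7) and Lemma 3.1(i), the image of this group in $Sp(2d,\mathbb R)$ contains a set of positive Haar measure, so the image is everything. In particular the group contains $-tI$ for some $t>0$. This says that $-(t+1)Q$ is a cubic form. Thus $Q=Q(u)$ is a cubic form on $\mathbb R^{2d}$, and (5.7) holds everywhere by continuity.

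*Step 3: the Hamiltonian case.* The trilinear form $[Df\,w,D^2f(u,v)]$ is symmetric. Define a symmetric bilinear map $\Xi$ by $[w,\Xi(u,v)]=2Q(u,v,w)$, where $Q$ has been polarized. Then (5.7) becomes
$$D^2f(u,v)=\Xi(Df\,u,Df\,v)-Df\,\Xi(u,v).$$
This says that $f$ preserves the equation $\ddot x=\Xi(\dot x,\dot x)$. Translations preserve it too, and hence so does the flow $f^{-1}(f(\cdot)+te)$, for each $e\in\mathbb R^{2d}$. Its generator $Y=(Df)^{-1}e$ therefore satisfies
$$D^2Y(u,v)=\Xi(DYu,v)+\Xi(u,DYv)-DY\,\Xi(u,v).$$

The field $Y$ is symplectic, so its Fourier coefficient at $k\ne0$ has the form $zJk$ with $z\in\mathbb C$. Take $u=v=k$. The $k$th coefficient on the left is $z$ times a nonzero real vector, while that on the right is $iz$ times a real vector. Hence $z=0$. Thus $Df$ is constant, contrary to $(H_1)$.

*Step 4: the surface case.* Since $Q$ is odd, there is $e\ne0$ with $Q(e)=0$. By (5.7), the vector $z(t)=Df(x+te)e$ satisfies $[z,\dot z]=2Q(z)$. Its argument is monotone and cannot cross a zero of $Q$, so it converges as $t\to\infty$. The line $x+te$ is recurrent in $\mathbb T$, so the argument is constant. Hence $Q(Df(x)e)=0$ for all $x$.

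If $Q\not\equiv0$, the matrices $Df(x)$ therefore permute a finite nonempty set of lines. If $Q\equiv0$, the argument applies to every $e$. Averaging $z(t)$ then shows that $Df(x)e$ is parallel to $A_*e$, where $A_*$ is the linear part of $f$. So $Df(x)$ is always a multiple of $A_*$. Both conclusions contradict $(H_1)$. ∎

## 6 Proofs of Theorems 2.4 and 2.5

### 6.1 Proof of Theorem 2.4

The lower bound follows from Theorem 2.1. For the upper bound, fix $\alpha<s<s'<2$ and put $N=\lceil(\varepsilon/\delta)^{s'}\rceil$. Since $N\delta\to0$, we may work on $\mathcal G$ and on the coupling event.

*Step 1.* We find a long contracting stretch. Since $\|\Phi(n,0)\|\ge e^{-Cn}$,
$$\mathbb E\|\Phi(n,0)\|^{-s}\le e^s+\sum_{1\le\beta\le Cn}e^{s(\beta+1)}\,\mathbb P\big(\|\Phi(n,0)\|\le e^{-\beta}\big).$$
The left-hand side grows exponentially, because $\Lambda(s)>0$. Hence there are integers $n_1,\beta\ge1$ such that
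$$\mathbb P\big(\|\Phi(n_1,0)\|\le e^{-\beta}\,\big|\,\text{past}\big)\ge e^{-s\beta}.$$

Put $i_*=\lceil\beta^{-1}\log(\ell\varepsilon/\delta)\rceil$ and $n_*=i_*n_1$. Let $k$ be the first positive multiple of $n_*$ that is preceded by $i_*$ consecutive blocks of length $n_1$, each with derivative of norm at most $e^{-\beta}$. Each trial succeeds with conditional probability at least $c(\ell\varepsilon/\delta)^{-s}$. Therefore $\mathbb P(k+2\ell\le N)\to1$.

Shift $k$ to $0$. By the strong Markov property, (3.1), Lemma 3.2 and (3.12), with probability tending to one we also have
$$D_0^+\le\delta^{-1/8},\qquad\max_{0<n\le\ell}H_n\le\delta^{-1/8}.$$

*Step 2.* Suppose that $y+w$ is an exact orbit with $|w_n|\le\varepsilon$ on $[-n_*,2\ell]$. Then $w_n=(A_{n-1}+O(\varepsilon))w_{n-1}-\delta\xi_n$. On $[-n_*,0]$ the cocycle contracts at a uniform exponential rate. Moreover, $\|\Phi(0,-n_*)\|\le\delta/(\ell\varepsilon)$ and $n_*\varepsilon\to0$. It follows that
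$$w_0=-\delta\sum_{-n_*<j\le0}\Phi(0,j)\xi_j+o(\delta).\tag{6.1}$$
In particular, $|w_0|\le C\delta$. The defect of $w$ is $O(\delta)$, so (3.11) with $n'=n+\ell$ gives $|w_n|\le C\delta^{7/8}$ for $0<n\le\ell$. Hence $r_j=-\delta\xi_j+O(\delta^{7/4})$ for $0<j\le\ell$.

Let $h_0\in S_0$ be a unit vector and put $h_j=\Psi(j,0)h_0$. By (3.7),
$$[h_0,w_0]=\delta\sum_{0<j\le\ell}[h_j,\xi_j]+o(\delta).$$
Comparison with (6.1) yields
$$\sum_{-n_*<j\le\ell}[h_j,\xi_j]=o(1),\tag{6.2}$$
with a deterministic bound on the right-hand side.

The time $k$ and the vectors $h_j$ depend only on $\{X_n\}$. Condition on this chain and on every error except $\xi_0$. Then (6.2) confines $\xi_0$ to a strip of width $o(1)$. Since $\xi_0$ is bounded and has a density, this has probability $o(1)$, uniformly over strips. Hence $\mathbb P(T(\varepsilon)\ge N)\to0$. ∎

### 6.2 Proof of Theorem 2.5

The constant $C_p$ does not depend on $f$. Also, $\pi$ depends continuously on $f$, by uniqueness and equicontinuity. Expectations of continuous functions of finitely many $A_n$ are therefore continuous in the $C^1$ topology. For $d=1$, $(H_1)$ says that the generated group contains two hyperbolic matrices with no common eigenvector, which is an open condition.

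(i) At an area-preserving map, the proof of Lemma 3.2 gives the strict inequality $g(n)<1/(2C_p)$ for the normalized products $\hat A_n$, for some $n$ and $s_0$. This inequality persists for nearby maps. Hence $\mathbb E\|\hat A_n\|^{-s_0}\le Ce^{-cn}$, uniformly in a neighborhood. Now
$$\|\Phi(n,0)\|^{-2}\le(\min\chi)^{-n}\|\hat A_n\|^{-s_0},$$
so $\Lambda(2)<0$ in a smaller neighborhood. Jensen's inequality gives $\lambda_1\ge-\Lambda(2)/2>0$, and so $\alpha>2$.

(ii) *Step 1.* The exponent $\lambda_1=\inf_nn^{-1}\mathbb E\log\|\Phi(n,0)\|$ is upper semicontinuous in $f$. By the Markov property,
$$\lambda_1\ge\frac1n\inf_{x,\,|e|=1}\mathbb E\big[\log|\Phi(n,0)e|\,\big|\,X_{-1}=x\big].$$
Under $(H_1)$ the right-hand side tends to $\lambda_1$, by Lemma 3.2(i) and (3.1). Thus $\lambda_1$ is continuous wherever $(H_1)$ holds.

*Step 2.* If $(H_1)$ holds and $\lambda_1=0$, then $\Lambda(s)>0$ for every $s>0$. To see this, we use Le Page's central limit theorem (Bougerol and Lacroix 1985, Part A, Theorem V.5.1). It states that, for i.i.d. strongly irreducible and proximal matrices with an exponential moment, the logarithmic norm of the product satisfies a central limit theorem with positive variance.

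Apply this theorem to the products of the $A_n$ over regeneration cycles. With probability bounded below, the first $k$ cycles have total length at most $Ck$ and a product of norm at most $e^{-\sqrt k}$. Hence some $n\le Ck$ satisfies
$$\mathbb E\|\Phi(n,0)\|^{-s}\ge ck^{-1}e^{s\sqrt k}.$$
By (3.2), $\Lambda(s)>0$, and this inequality persists for nearby maps.

*Step 3.* For $t\in[0,1]$, put $g_t(x)=x+\frac t{4\pi}\sin2\pi x$. Let $f_t$ be $g_t\times g_t$ followed by the two shears
$$(x,y)\mapsto\Big(x+\frac{1-t}{2\pi}\sin2\pi y,\ y\Big),\qquad(x,y)\mapsto\Big(x,\ y+\frac{1-t}{2\pi}\sin2\pi x\Big).$$
With $k=1-t$, the normalized derivatives at $(0,0)$ and $(\frac12,\frac12)$ are
$$\begin{pmatrix}1&k\\k&1+k^2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&-k\\-k&1+k^2\end{pmatrix}.$$
For $t<1$ these are hyperbolic and have no common eigenvector, so $(H_1)$ holds.

The map $f_0$ preserves area, so $\lambda_1(f_0)>0$. The map $f_1$ is a product of two circle diffeomorphisms that are not rotations. Formula (3.3), applied to each coordinate, gives $\lambda_1(f_1)<0$. By Step 1 there is $t_0\in(0,1)$ such that $\lambda_1(f_{t_0})=0$ and $\lambda_1(f_t)>0$ for $t<t_0$.

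For $t$ slightly smaller than $t_0$, Step 2 gives $\Lambda(\alpha_0)>0$, and hence $\alpha<\alpha_0$. Since $f_t$ does not preserve area, (3.3) gives $\lambda_1+\lambda_2<0$. All these properties persist in a neighborhood of $f_t$. ∎

## References

Anosov, D. V. (1967). Geodesic flows on closed Riemannian manifolds of negative curvature. *Proc. Steklov Inst. Math.* 90.

Arnold, V. I. (1967). On a characteristic class entering into conditions of quantization. *Funct. Anal. Appl.* 1, 1–13.

Baxendale, P. H. (1989). Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms. *Probab. Theory Related Fields* 81, 521–554.

Benoist, Y. and J.-F. Quint (2016). *Random Walks on Reductive Groups*. Springer.

Blumenthal, A., J. Xue and L.-S. Young (2017). Lyapunov exponents for random perturbations of some area-preserving maps including the standard map. *Ann. of Math.* 185, 285–310.

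Bochi, J. and P. Lessa (2025). On the distribution of the angle between Oseledets spaces. arXiv:2503.04612.

Bougerol, P. and J. Lacroix (1985). *Products of Random Matrices with Applications to Schrödinger Operators*. Birkhäuser.

Bowen, R. (1975). ω-limit sets for Axiom A diffeomorphisms. *J. Differential Equations* 18, 333–339.

Chow, S.-N. and K. J. Palmer (1992). On the numerical computation of orbits of dynamical systems: the higher dimensional case. *J. Complexity* 8, 398–423.

Collamore, J. F. and S. Mentemeier (2018). Large excursions and conditioned laws for recursive sequences generated by random matrices. *Ann. Probab.* 46, 2064–2120.

Goldsheid, I. Ya. and G. A. Margulis (1989). Lyapunov indices of a product of random matrices. *Russian Math. Surveys* 44(5), 11–71.

Grebogi, C., S. M. Hammel, J. A. Yorke and T. Sauer (1990). Shadowing of physical trajectories in chaotic dynamics: containment and refinement. *Phys. Rev. Lett.* 65, 1527–1530.

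Guivarc'h, Y. and A. Raugi (1985). Frontière de Furstenberg, propriétés de contraction et théorèmes de convergence. *Z. Wahrsch. Verw. Gebiete* 69, 187–242.

Hammel, S. M., J. A. Yorke and C. Grebogi (1987). Do numerical orbits of chaotic dynamical processes represent true orbits? *J. Complexity* 3, 136–145.

Hammel, S. M., J. A. Yorke and C. Grebogi (1988). Numerical orbits of chaotic processes represent true orbits. *Bull. Amer. Math. Soc.* 19, 465–469.

Kesten, H. (1973). Random difference equations and renewal theory for products of random matrices. *Acta Math.* 131, 207–248.

Monakov, G. and S. Tikhomirov (2020). Probabilistic shadowing in linear skew products. arXiv:2012.08264.

Sauer, T., C. Grebogi and J. A. Yorke (1997). How long do numerical chaotic solutions remain valid? *Phys. Rev. Lett.* 79, 59–62.

Sauer, T. and J. A. Yorke (1991). Rigorous verification of trajectories for the computer simulation of dynamical systems. *Nonlinearity* 4, 961–979.

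Tikhomirov, S. (2014). Shadowing in linear skew products. arXiv:1411.1541.

Tikhomirov, S. (2015). Hölder shadowing on finite intervals. *Ergodic Theory Dynam. Systems* 35, 2000–2016.

Wegner, F. (1981). Bounds on the density of states in disordered systems. *Z. Phys. B* 44, 9–15.
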